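\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Non-uniqueness of Poiseuille flow]{Steady periodic Navier--Stokes flows
in straight pipes and non-uniqueness of Poiseuille flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Poiseuille flow need not be the only bounded steady flow of a viscous
incompressible fluid through a straight pipe with given flux. For an open set of smooth,
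bounded, simply connected cross-sections $D\subset\R^2$, the unforced stationary
Navier--Stokes system in $D\times\R$ with the no-slip condition has a curve of solutions
which bifurcate from a Poiseuille flow and are periodic and nonconstant along the axis.
Hence the Liouville property associated with Leray's problem fails at large Reynolds number.
\end{abstract}

\maketitle

\section{Introduction and statement of the result}

An old question in the theory of viscous fluids asks for all bounded solutions of
\begin{equation}\label{NS}
\left\{
\begin{array}{rcll}
-\Delta u+(u\cdot\nabla)u+\nabla p&=&0&\text{in } D\times\R,\\[1mm]
\dv u&=&0&\text{in } D\times\R,\\[1mm]
u&=&0&\text{on }\partial D\times\R,
\end{array}\right.
\end{equation}
where $D\subset\R^2$ is a smooth bounded domain. We use coordinates $(x,y)\in D$ and
$z\in\R$. The flux $\Phi=\int_D u_3\,dx\,dy$ of a solution does not depend on $z$. If $U$
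solves
\begin{equation}\label{torsion}
-\Delta U=1\ \text{ in }D,\qquad U=0\ \text{ on }\partial D,
\end{equation}
then $u=R\,U e_3$, $p=-Rz$ solves \eqref{NS} for every $R\in\R$. These are the Poiseuille
flows, one for each value of $\Phi$. The Liouville problem for the pipe is to decide whether
they are the only bounded solutions.

\medskip

The question arises from Leray's problem, in which one looks for a steady flow through a
domain with cylindrical outlets that tends to a Poiseuille flow in each of them, see
\cite[Chapter XIII]{Ga}. C. J. Amick \cite{Am} solved it for small flux. O. A. Ladyzhenskaya
and V. A. Solonnikov \cite{LS} constructed, for every flux, a solution whose Dirichlet integral
is uniformly bounded on pieces of unit length, and identified its behaviour at infinity when
the flux is small. Limits of translates of their solution along an outlet are bounded solutions
of \eqref{NS}. A Liouville theorem would therefore remove the restriction on the flux. This
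approach is described, for instance, by Y. Wang and C. Xie in \cite{WX}.

\medskip

The Liouville property is known for small flux; refined bounds for simply connected
cross-sections were recently given by Z. Li and Z. Wu \cite{LW}. For large flux there are
results in special geometries. Local uniqueness of Poiseuille flow has been studied in the
plane channel \cite{Ra,SWX1,GGKRS} and among axisymmetric flows in the circular pipe
\cite{WX}. K. Sha, Y. Wang and C. Xie \cite{SWX2} proved that a bounded axisymmetric solution
in the circular pipe with $u_3\geq0$ is a Poiseuille flow.

\medskip

The known examples of non-uniqueness are of a different nature. Taylor vortices \cite{Ve} are
driven by a moving wall. The steady flow in the circular pipe found in \cite{Sharp} is
unbounded. The non-laminar pipe flows constructed in \cite{Se,Thr} are travelling waves, as are
the unstable modes computed in grooved channels in \cite{MMF}. To our knowledge no bounded
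solution of \eqref{NS} other than the Poiseuille flows has been exhibited, for any
cross-section.

\medskip

In this paper we answer the Liouville problem in the negative. Let $\mathcal C$ be the closure
of $C_c^\infty(\R^2;\R^2)$ in the $C^1$ norm, and for small $\theta\in\mathcal C$ put
$D^\theta=(\mathrm{id}+\theta)(D)$.

\begin{theorem}\label{main}
There exist a bounded, simply connected domain $D_*\subset\R^2$ with $C^\infty$ boundary and
$\varepsilon>0$ with the following property. Let $D=D_*^\theta$, where $\theta\in\mathcal C$
is smooth and $\|\theta\|_{C^1}<\varepsilon$. Then there are smooth solutions $(u_a,p_a)$ of
\eqref{NS} and numbers $R_a,T_a>0$, defined for $a\in\R$ close to $0$, such that:
\begin{enumerate}
\item $u_a$ and $p_a+R_az$ have period $T_a$ in $z$;
\item $u_0$ is the Poiseuille flow $R_0Ue_3$;
\item for $a\neq0$ the field $u_a$ depends on $z$, and $T_a$ is its least period.
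\end{enumerate}
The numbers $R_a,T_a$ are real analytic in $a$, and so is $u_a$, with values in $H^1$, once
the period is rescaled to $2\pi$.
\end{theorem}

Among these cross-sections there are some with real analytic boundary. The scaling
$u\mapsto\ell^{-1}u(\cdot/\ell)$ multiplies the flux by $\ell$, and the reflection in $z$
changes its sign. This gives:

\begin{corollary}
For every $\Phi\ne0$ there is a bounded, simply connected $D$ with real analytic boundary for
which \eqref{NS} has a smooth bounded solution of flux $\Phi$ that is not a Poiseuille flow.
This solution belongs to the class of Ladyzhenskaya and Solonnikov, and it has no limit as
$z\to+\infty$ or $z\to-\infty$.
\end{corollary}

The domain $D_*$ is close to a long chain of ellipses that communicate through narrow slits.
For long axial waves, an elongated ellipse multiplies the pressure of the transposed linearized
problem by a factor which is not real. The phases add up along the chain, and a stationary mode
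appears when they make a full turn.

We point out that $D_*$ is not convex and that the proof gives no numerical value of $R_0$.
The theorem says nothing about the circular pipe. It rules out a general Liouville theorem as a
way to Leray's problem, but it does not decide that problem.

\section{Reformulation of the problem}

Let $\T=\R/2\pi\mathbb Z$. We treat the wave number $\kappa=2\pi/T$ as an unknown, and look
for solutions of \eqref{NS} of the form
\[
R\,Ue_3+u(x,y,\kappa z),\qquad -Rz+p(x,y,\kappa z),
\]
with $(u,p)$ defined on $D\times\T$. With
$\nabla_\kappa=(\partial_x,\partial_y,\kappa\partial_z)$, the system becomes
$F(u,p;\kappa,R)=0$, where
\[
F=\Big(-\nabla_\kappa^2u+\kappa RU\partial_zu+R(u\cdot\nabla U)e_3
+(u\cdot\nabla_\kappa)u+\nabla_\kappa p,\ \ -\nabla_\kappa\cdot u\Big).
\]
This is a continuous polynomial map from
$H^1_0(D\times\T;\R^3)\times L^2_0\times\R^2$ to $H^{-1}\times L^2_0$, where $L^2_0$ denotes
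the functions of mean zero. It vanishes for $(u,p)=0$, and we want to find other zeros close to
these.

From now on $\nabla$, $\dv$ and $\Delta$ act on $(x,y)$. We write $\|\cdot\|$ for the $L^2$
norm, $\|\cdot\|_{-1}$ for the norm dual to $\|\nabla\cdot\|$ on $H^1_0$, and $[q]_E$ for the
mean of $q$ over $E$. Functions in $H^1_0$ are extended by zero.

\section{The linearized operator and its transpose}

Let $X=H^1_0(D;\C^2)\times H^1_0(D;\C)\times L^2(D;\C)$, and let $X'$ be its dual for the
bilinear pairing $\langle\cdot,\cdot\rangle$. On the Fourier mode $(v,w,p)e^{inz}$ the
linearization of $F$ at $0$ acts as $L(n\kappa,R)$, where $L(\kappa,R):X\to X'$ is given by
\[
L(\kappa,R)\begin{pmatrix}v\\ w\\ p\end{pmatrix}=
\begin{pmatrix}
(-\Delta+\kappa^2+i\kappa RU)v+\nabla p\\
(-\Delta+\kappa^2+i\kappa RU)w+R\,v\cdot\nabla U+i\kappa p\\
-\dv v-i\kappa w
\end{pmatrix}.
\]
This is a compact perturbation of the direct sum of the Stokes and Laplace operators, so it is
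Fredholm of index zero.

\begin{definition}
A point $(\kappa,R)\in(0,\infty)^2$ is \emph{neutral} if $L=L(\kappa,R)$ is not invertible. A
neutral point is \emph{simple} if $\ker L=\C\varphi$, $\ker L^T=\C\varphi^*$, and the complex
numbers $\langle\partial_\kappa L\,\varphi,\varphi^*\rangle$,
$\langle\partial_RL\,\varphi,\varphi^*\rangle$ are linearly independent over $\R$. It is
\emph{nonresonant} if $(n\kappa,R)$ is not neutral for any integer $n\ge2$.
\end{definition}

\begin{lemma}\label{basic}
\begin{enumerate}
\item Neutral points satisfy $\kappa\le CR$, where $C$ depends only on the radius of a disc
containing $D$.
\item Let $(\kappa_0,R_0)$ be a simple neutral point of $D$. For $\theta$ in a ball
$\mathcal B$ around $0$ in $\mathcal C$, the domain $D^\theta$ has exactly one neutral point
$(\kappa(\theta),R(\theta))$ near $(\kappa_0,R_0)$. It is simple and depends analytically on
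$\theta$. For each $n\geq2$ the closed set
\[
Z_n=\{\theta\in\mathcal B:\ (n\kappa(\theta),R(\theta))\text{ is neutral for }D^\theta\}
\]
is either nowhere dense or equal to $\mathcal B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u=(v,w)$ be the velocity of a nonzero element of $\ker L$. Then $u\neq0$. Testing with
$\bar u$ and taking real parts we get
\[
\|\nabla u\|^2+\kappa^2\|u\|^2\le R\,\|\nabla U\|\,\|u\|_{L^4}^2\le CR\,\|u\|\,\|\nabla u\|,
\]
which proves (1).

For (2), compose all functions with $\mathrm{id}+\theta$. The coefficients of the weak
formulations are rational in $\nabla\theta$, so $U\in H^1_0(D)$ and then $L$ are analytic in
$\theta$. By the Schur complement, an analytic family of Fredholm operators of index zero
locally fails to be invertible exactly on the zero set of a complex valued analytic function.
Near $(\kappa_0,R_0,0)$ this function has differential $\langle dL\,\varphi,\varphi^*\rangle$,
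so the implicit function theorem applies. The same local description and the identity theorem
show that the interior of $Z_n$ is closed in $\mathcal B$.
\end{proof}

To detect neutral points we use the transposed operator. Fix two nonempty open sets
$E',E''\subset D$. For $(\lambda,\kappa^2)\in\C^2$ consider the following system for
$(v,w,q)\in X$:
\begin{equation}\label{S}
\left\{
\begin{array}{l}
(-\Delta+\kappa^2+\lambda U)v+\lambda w\nabla U+\nabla q=0,\\[1mm]
(-\Delta+\kappa^2+\lambda U)w-q=0,\\[1mm]
\dv v+\kappa^2\big(w-|E''|^{-1}\one_{E''}\int_Dw\big)=0 .
\end{array}\right.
\end{equation}
The left-hand sides, together with $[q]_{E'}$, define a Fredholm operator of index zero from
$X$ to $(H^{-1})^3\times L^2_0\times\C$. We call $(\lambda,\kappa^2)$ \emph{admissible} if this
operator is invertible. In that case \eqref{S} has exactly one solution with $[q]_{E'}=1$, and
we define the \emph{characteristic function}
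\[
\chi(\lambda,\kappa^2)=\int_Dw .
\]
It is holomorphic on the open set of admissible points.

\begin{proposition}\label{char}
Let $\kappa,R>0$ and let $(i\kappa R,\kappa^2)$ be admissible. Then $(\kappa,R)$ is neutral if
and only if $\chi(i\kappa R,\kappa^2)=0$. It is simple if, in addition, the map
$(\kappa,R)\mapsto\chi(i\kappa R,\kappa^2)\in\C\simeq\R^2$ has nonzero Jacobian there.
\end{proposition}

\begin{proof}
Put $\lambda=i\kappa R$. The three components of $L^T(v,i\kappa w,q)$ are the left-hand side
of the first equation of \eqref{S}, $i\kappa$ times that of the second, and
$-\dv v-\kappa^2w$. If they vanish, then $\int_Dw=0$ and \eqref{S} holds. Conversely, for the
normalized solution of \eqref{S}, the vector $\varphi^*=(v,i\kappa w,q)$ satisfies
\begin{equation}\label{LT}
L^T\varphi^*=-\kappa^2\chi\,\mathbf e,\qquad \mathbf e=(0,0,|E''|^{-1}\one_{E''}).
\end{equation}
So $\ker L^T$ is $\C\varphi^*$ if $\chi=0$, and is trivial otherwise. Suppose that $\chi=0$ and
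$\ker L=\C\varphi$. By admissibility the range of $L^T$ and $\mathbf e$ span $X'$, hence
$\langle\mathbf e,\varphi\rangle\ne0$. Differentiating \eqref{LT} and pairing with $\varphi$
gives
$\langle dL\,\varphi,\varphi^*\rangle=-\kappa^2\langle\mathbf e,\varphi\rangle\,d\chi$.
\end{proof}

\section{Background on the Stokes system}\label{recall}

We collect two classical facts, which can be found in \cite[Chapters III and IV]{Ga}.

\subsection{The divergence equation}
Let $\omega\subset\R^2$ be a domain which is star-shaped with respect to every point of a disc
of radius $\varrho$ and has diameter at most $K\varrho$. By Bogovskii's theorem, every
$g\in L^2_0(\omega)$ is the divergence of some $\psi\in H^1_0(\omega)^2$ with
$\|\nabla\psi\|\le C(K)\|g\|$. By duality,
\begin{equation}\label{necas}
\|q-[q]_\omega\|_{L^2(\omega)}\le C(K)\,\|\nabla q\|_{-1}\qquad\text{for }q\in L^2(\omega).
\end{equation}

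\subsection{Existence and regularity}
Let $\omega$ be smooth and bounded, $f\in H^{-1}$ and $g\in L^2_0$. The problem
$-\Delta v+\nabla q=f$, $\dv v=g$ has a unique solution in $H^1_0\times L^2_0$. For $f=0$, the
field $v$ minimizes the Dirichlet integral among the fields in $H^1_0$ with divergence $g$. By
Cattabriga's theorem,
$\|v\|_{W^{2,4}}+\|q\|_{W^{1,4}}\le C(\|f\|_{L^4}+\|g\|_{W^{1,4}})$.

\section{The long-wave system in an ellipse}

Let $E$ be the interior of an ellipse, possibly a disc. A \emph{vertex} of $E$ is a boundary
point lying on an axis of symmetry. Let $U$ solve \eqref{torsion} in $E$. We study \eqref{S}
with $\kappa=0$:
\begin{equation}\label{C}
\left\{
\begin{array}{ll}
-\Delta v+\lambda Uv+\lambda w\nabla U+\nabla q=0,\quad \dv v=0&\text{in }E,\\[1mm]
-\Delta w+\lambda Uw=q&\text{in }E,\\[1mm]
v=0,\quad w=0&\text{on }\partial E.
\end{array}\right.
\end{equation}
We call $\lambda\in\C$ \emph{regular} for $E$ if \eqref{C} has exactly one solution with
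$[q]_E=1$, and $q$ vanishes at no vertex.

\begin{lemma}\label{chamber}
The values that are not regular form a closed discrete subset of $\C\setminus\{0\}$. The
solution is meromorphic in $\lambda\in\C$, with values in
$W^{2,4}\times W^{2,4}\times W^{1,4}$. For regular $\lambda$ it is invariant under the
symmetries of $E$, and $\nabla v=0$ at every vertex.
\end{lemma}

\begin{proof}
Weak solutions have the stated regularity by Section \ref{recall}. For $\lambda=0$ the unique
solution is $(0,U,1)$. The first two claims then follow from the analytic Fredholm theorem, and
the invariance follows from uniqueness. At a vertex, the tangential derivative of $v$ vanishes
by the boundary condition. The normal derivative of the normal component vanishes because
$\dv v=0$. The tangential component vanishes on the whole axis of symmetry, so its normal
derivative is zero as well.
\end{proof}

Given an \emph{entry} vertex $a$ and an \emph{exit} vertex $b$, we normalize the solution by
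$q(a)=1$ and define the meromorphic functions
\[
\mu(\lambda)=q(b),\qquad m(\lambda)=\int_Ew .
\]
They are real for real $\lambda$. If $E$ is dilated by the factor $s^{1/4}$, they become
$\mu(s\lambda)$ and $s\,m(s\lambda)$. Exchanging $a$ and $b$ replaces $\mu$ by $1/\mu$. We
denote Taylor coefficients at $\lambda=0$ by subscripts. The first ones are
\begin{equation}\label{first}
v_0=v_1=0,\quad q_0=1,\quad w_0=U,\quad q_1=-\tfrac12U^2,\quad -\Delta w_1=-\tfrac32U^2 .
\end{equation}
In particular $m(0)>0$ and $\mu=1+O(\lambda^2)$.

\begin{lemma}\label{disc}
For the unit disc $\mu\equiv1$, and $m=b_0+b_1\lambda+b_2\lambda^2+\cdots$ with $b_0>0$,
$b_1<0$ and $b_2>0$.
\end{lemma}

\begin{proof}
By symmetry $v=0$ and $q$ is radial, so $\mu\equiv1$. By \eqref{first}, $w_0>0>w_1$. Since
$\nabla q_2=-w_1\nabla U$ and $q_2=0$ on the boundary, $q_2>0$ inside. Then
$-\Delta w_2=q_2-Uw_1>0$, and $w_2>0$.
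\end{proof}

The whole construction rests on the next computation.

\begin{proposition}\label{thin}
Let $E_\ell=\{x^2/\ell^2+y^2<1\}$, with entry $(\ell,0)$ and exit $(0,1)$. If $\ell$ is large
enough, then
\[
\gamma(\lambda):=\log\mu(\lambda)=\gamma_2\lambda^2+\gamma_3\lambda^3+O(\lambda^4),
\qquad\text{with }\gamma_2<0<\gamma_3 .
\]
\end{proposition}

\begin{proof}
\textbf{First step: the limit $\ell\to\infty$.}
Put $e=\ell^{-2}$, $x=\ell\xi$ and $v=(V/\ell,W/\ell^2)$. Let
$\Delta_e=\partial_y^2+e\,\partial_\xi^2$ and $P=1-\xi^2-y^2$. Then $U=P/(2+2e)$, and
\eqref{C} becomes, in the unit disc,
\begin{equation}\label{Ce}
\left\{
\begin{array}{l}
(-\Delta_e+\lambda U)V+\lambda w\,\partial_\xi U+\partial_\xi q=0,\\[1mm]
e(-\Delta_e+\lambda U)W+\lambda w\,\partial_yU+\partial_yq=0,\\[1mm]
(-\Delta_e+\lambda U)w=q,\qquad \partial_\xi V+\partial_yW=0 .
\end{array}\right.
\end{equation}
We use Fischer's classical argument for polynomial solvability on ellipses. The maps
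$f\mapsto\Delta_e(Pf)$ and $f\mapsto\Delta_e^2(P^2f)$ send the polynomials of degree at most
$d$ to themselves. Integration by parts shows that they are injective for every $e\ge0$,
including $e=0$. So they are invertible, with inverses continuous in $e\geq0$.

At order $\lambda^n$, $n\geq1$, the first two equations read
\[
-\Delta_eV_n+\partial_\xi q_n=f^{(1)},\qquad -e\Delta_eW_n+\partial_yq_n=f^{(2)},
\]
where $f^{(1)},f^{(2)}$ involve only lower orders. We take
$(V_n,W_n)=(\partial_y\psi,-\partial_\xi\psi)$, where $\psi$ is the polynomial divisible by
$P^2$ with $\Delta_e^2\psi=\partial_\xi f^{(2)}-\partial_yf^{(1)}$. The two equations then
determine a polynomial $q_n$ with $q_n(1,0)=0$, and the third determines a polynomial $w_n$
divisible by $P$. By induction we obtain a formal solution whose coefficients are polynomials
depending continuously on $e\ge0$. For $e>0$ it is, by uniqueness, the Taylor series of the true
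solution. It is therefore enough to prove the two inequalities for the formal solution with
$e=0$.

\medskip
\textbf{Second step: the pressure along the wall.}
Let $e=0$. All identities below are between formal power series. For $0<\xi<1$ we use
$h=\sqrt{1-\xi^2}$ as a variable in place of $\xi$, and we set
\[
\eta=y/h,\qquad \tau=1-\eta^2,\qquad \zeta=\lambda h^4,\qquad Q(h)=q|_{y=h}.
\]
Since $U=(h^2-y^2)/2$, the second and third equations of \eqref{Ce} give
$q=Q\,g(\eta,\zeta)$ and $w=Q\,h^2\omega(\eta,\zeta)$, where $g$ and $\omega$ are the unique
series with
\[
-\omega''+\tfrac12\zeta\tau\omega=g,\qquad g'=\zeta\eta\,\omega,\qquad
\omega(\pm1)=0,\quad g(1)=1 .
\]
Primes denote $\partial_\eta$. Let $\vartheta$ solve
$-\vartheta''+\frac12\zeta\tau\vartheta=1$, $\vartheta(\pm1)=0$. All three series are even in
$\eta$, and we write $\langle f\rangle=\int_0^1f\,d\eta$. At fixed $y$,
\[
\partial_hq+\lambda w\,\partial_hU=\frac{dQ}{dh}\,g+\frac{4\zeta Q}{h}\,S,
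\qquad S=\partial_\zeta g+\tfrac14\tau\omega .
\]
Multiply the first equation of \eqref{Ce} by $\vartheta$ and integrate in $y$. The terms in $V$
disappear, because $\int_{-h}^hV\,dy=0$. Moreover
$\langle g\vartheta\rangle=\langle\omega\rangle$, $Q(0)=1$ and $Q(1)=\mu$. We conclude that
$\log Q=\gamma(\lambda h^4)$, with
\begin{equation}\label{gamma}
\frac{d\gamma}{d\zeta}=-\frac{\langle S\vartheta\rangle}{\langle\omega\rangle}.
\end{equation}

\medskip
\textbf{Third step: the coefficients.}
Subscripts now refer to powers of $\zeta$. The moments $\langle\tau^n\rangle$ for $n=1,2,3,4$
are $\frac23,\frac8{15},\frac{16}{35},\frac{128}{315}$. The solution of $-G_n''=\tau^n$,
$G_n(\pm1)=0$ is given by
\[
G_0=\frac\tau2,\qquad G_n=\frac{\tau^{n+1}}{(2n+1)(2n+2)}+\frac{2n}{2n+1}\,G_{n-1}.
\]
Thus $G_n$ is a combination of $\tau,\dots,\tau^{n+1}$ with positive coefficients, and the
coefficient of $\tau$ is $\frac12\langle\tau^n\rangle$. From
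$g_{n+1}=-\frac12\int_0^\tau\omega_n\,d\tau$ we find successively
\begin{gather*}
\omega_0=\frac\tau2,\qquad g_1=-\frac{\tau^2}8,\qquad
\omega_1=-\frac38G_2=-\frac{\tau^3+2\tau^2+8\tau}{80},\\
g_2=\frac{\tau^4}{640}+\frac{\tau^3}{240}+\frac{\tau^2}{40},\qquad
\omega_2=\frac{G_4}{128}+\frac{G_3}{60}+\frac{3G_2}{40}.
\end{gather*}
So $\omega_2$ is a positive combination of $\tau,\dots,\tau^5$, in which $\tau$ has the
coefficient $\frac1{630}+\frac2{525}+\frac1{50}=\frac8{315}$. A monomial $\tau^j$ in $\omega_n$
contributes $\frac{j-2n-1}{4(j+1)}\tau^{j+1}$ to $S_n$. Hence
\[
S_0=0,\qquad S_1=\frac{\tau^3}{480}+\frac{\tau^2}{40}\geq0,\qquad S_2\le-\frac{4\tau^2}{315}.
\]
Also $\vartheta_0=\tau/2$ and $\vartheta_1=-G_2/4\le0$. Therefore
$\langle\omega\rangle=\frac13-\frac3{35}\zeta+\cdots$ and
$\langle S\vartheta\rangle=A\zeta-B\zeta^2+\cdots$, where
\[
A=\frac{29}{4725},\qquad B\ge\frac2{315}\langle\tau^3\rangle=\frac{32}{11025}.
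\]
Formula \eqref{gamma} now gives
\[
\gamma_2=-\frac32A<0,\qquad \gamma_3=B-\frac9{35}A\ge\frac{480-261}{165375}>0 .\qedhere
\]
\end{proof}

\section{A formula for the characteristic function of a chain of ellipses}

A \emph{chain} is a sequence of disjoint ellipses $E_1,\dots,E_J$ such that $\overline E_j$
and $\overline E_{j+1}$ meet in a single point $a_j$, which is a vertex of both, while the
closures of non-consecutive ellipses are disjoint. We also fix vertices $a_0$ of $E_1$ and $a_J$
of $E_J$, and in this section we put $E=\bigcup E_j$. We call $\lambda$ regular for the chain if
it is regular for every $E_j$. Let $\mu_j,m_j$ be the functions attached to $E_j$ with entry
$a_{j-1}$ and exit $a_j$. For $\rho\in\C$ consider the recurrence
\begin{equation}\label{rec}
M_0=0,\qquad M_j=M_{j-1}+m_j(\lambda)\,c_j,\qquad c_{j+1}=\mu_j(\lambda)\,c_j+\rho M_j ,
\end{equation}
and define $\chi_0(\lambda,\rho)$ as the value of $M_J$ when $c_1=1$.

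\medskip

We now open a slit of width $2\delta$ at each contact point $a_1,\dots,a_{J-1}$. Near $a_j$ take
orthonormal coordinates $(\xi,\eta)$ centred at $a_j$, in which
$E_{j+1}=\{\eta>f_+(\xi)\}$ and $E_j=\{\eta<-f_-(\xi)\}$. Fix a nondecreasing function
$\beta:[0,\infty)\to[0,1]$ which vanishes on $[0,1]$, is smooth on $(1,\infty)$, equals
$1/|\log(t-1)|$ for $t>1$ close to $1$, and equals $1$ on $[\frac32,\infty)$. Put
$f^\delta_\pm(\xi)=f_\pm(\xi)\beta(|\xi|/\delta)$. Let $D_\delta$ be the union of $E$ and of
the $J-1$ sets
\[
\{|\xi|<2\delta,\ |\eta|<\delta\}\setminus
\{|\xi|\ge\delta,\ -f_-^\delta(\xi)\le\eta\le f_+^\delta(\xi)\}.
\]
For small $\delta$ this is a simply connected domain. Its boundary is smooth and depends
smoothly on $\delta$: near the ends of a slit it has the equation
$|\xi|=\delta(1+\exp(-f_\pm(\xi)/|\eta|))$. Let $U_\delta$ solve \eqref{torsion} in $D_\delta$,
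and let $U_0$ solve it in each $E_j$. Let $\chi_\delta$ be the characteristic function of
$D_\delta$ with $E'=E_1$ and $E''=E_J$. This section is devoted to the following result.

\begin{proposition}\label{limit}
There is a constant $r>0$ with the following property. Let $K$ be a compact set of pairs
$(\lambda,\rho)\in\C^2$ with $\lambda$ regular for the chain. For small $\delta$ the points
$(\lambda,\rho\delta^2/r)$, $(\lambda,\rho)\in K$, are admissible for $D_\delta$, and
\[
\chi_\delta(\lambda,\rho\delta^2/r)\longrightarrow\nu(\lambda)\,\chi_0(\lambda,\rho)
\qquad\text{uniformly on $K$ as }\delta\to0 .
\]
Here $\nu(\lambda)\neq0$ is the value $q(a_0)$ for the solution of \eqref{C} in $E_1$ with
$[q]_{E_1}=1$.
\end{proposition}

We need two lemmas. The constants $C$ do not depend on $\delta$.

\begin{lemma}\label{est}
For $\psi\in H^1_0(D_\delta)$ and $q\in L^2(D_\delta)$,
\begin{gather}
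\int_{\partial E}|\psi|+\|\psi\|_{L^2(D_\delta\setminus E)}\le C\delta\,\|\nabla\psi\|,
\label{E1}\\
\sum_j\|q-[q]_{E_j}\|_{L^2(E_j)}+\|q\|_{L^2(D_\delta\setminus E)}
\le C\|\nabla q\|_{-1}+C\delta\sum_j|[q]_{E_j}| .\label{E2}
\end{gather}
Moreover $Y_\delta=(U_\delta-U_0)/\delta$ tends to $0$ weakly in $H^1(\R^2)$.
\end{lemma}

\begin{proof}
Only the discs of radius $4\delta$ around the contact points contribute to \eqref{E1}. In such a
disc $\psi$ vanishes on $\{\eta=0,\ |\xi|\ge\delta\}$. So \eqref{E1} follows from the
Poincar\'e and trace inequalities by scaling.

The first term of \eqref{E2} is bounded by \eqref{necas}. Up to a null set,
$D_\delta\setminus E$ is covered by the sets
$\{|\xi|<2\delta,\ f^\delta_\pm(\xi)<\pm\eta<\delta\}\subset D_\delta$. The function
$f_\pm^\delta$ is $O(\delta^2)$, vanishes for $|\xi|\leq\delta$, and is nondecreasing in
$|\xi|$. Hence each of these sets is star-shaped with respect to the disc $B\subset E$ of centre
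$(0,\pm\delta/2)$ and radius $\delta/4$. By \eqref{necas}, the $L^2$ norm of $q$ on it is at
most $C\|\nabla q\|_{-1}+C\|q\|_{L^2(B)}$. This gives \eqref{E2}.

Finally,
$\int\nabla(U_\delta-U_0)\cdot\nabla\psi
=\int_{D_\delta\setminus E}\psi-\int_{\partial E}\psi\,\partial_nU_0$,
so $Y_\delta$ is bounded in $H^1$ by \eqref{E1}. Any weak limit vanishes outside $E$ and is
harmonic in each $E_j$. Hence it is zero.
\end{proof}

For $1\le j<J$ let $(\phi_j,\pi_j)\in H^1_0(D_\delta)^2\times L^2(D_\delta)$ solve
\[
-\Delta\phi_j+\nabla\pi_j=0,\qquad
\dv\phi_j=\frac{\one_{E_j}}{|E_j|}-\frac{\one_{E_{j+1}}}{|E_{j+1}|},\qquad [\pi_j]_{E_J}=0 .
\]
This flow carries a unit flux through the $j$-th slit. Its local model is the flow through an
aperture in a wall, as in J. G. Heywood \cite{He}.

\begin{lemma}\label{slit}
There is $r>0$ such that $\delta^2\int\nabla\phi_i:\nabla\phi_j$ tends to $r$ if $i=j$ and to
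$0$ otherwise. Moreover $\delta^2\pi_j\to r\,\one_{E_1\cup\dots\cup E_j}$ in $L^2$.
\end{lemma}

\begin{proof}
Let $\Lambda=\{\eta=0,\ |\xi|\ge1\}$. Let $\mathcal K$ be the set of divergence-free fields
$\phi\in H^1_{loc}(\R^2)^2$ with $\nabla\phi\in L^2$ which vanish on $\Lambda$ and have upward
flux $1$ through $(-1,1)\times\{0\}$. Put $r=\inf_{\mathcal K}\|\nabla\phi\|^2$. It is positive
by the Poincar\'e and trace inequalities.

Call $\phi\in\mathcal K$ \emph{conical} if it is smooth, vanishes near $\Lambda$, and outside
some disc is homogeneous of degree $-1$ and supported in $\{|\xi|\le|\eta|\}$. One such field
$\phi^\circ$ comes from a stream function $\Theta(\xi/b(\eta))$, where $\Theta'$ is supported in
$(-1,1)$, $b>0$ is smooth, $b(0)=\frac12$, and $b=|\eta|$ for $|\eta|\ge1$. Conical fields are
dense in $\mathcal K$ for the Dirichlet norm. Indeed $\phi-\phi^\circ=\nabla^\perp\psi$, where
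$\nabla^2\psi\in L^2$ and $\psi$, $\nabla\psi$ vanish on $\Lambda$. The Poincar\'e inequality on
dyadic annuli allows us to cut $\psi$ off near infinity and near the two endpoints of $\Lambda$,
with a small error in $\|\nabla^2\psi\|$. What remains vanishes to first order on two straight
segments, and is approximated in $H^2$ by test functions supported off $\Lambda$.

Let $\alpha\in\R^{J-1}$. The field $\phi_\alpha=\sum\alpha_j\phi_j$ minimizes the Dirichlet
integral among the fields in $H^1_0(D_\delta)^2$ with the same divergence. Take a conical $\phi$,
and multiply $\delta^{-1}\phi((\xi,\eta)/\delta)$ by a fixed cutoff function supported in a
small disc around $a_j$. For small $\delta$ the result is in $H^1_0(D_\delta)^2$. Its divergence
is independent of $\delta$, is supported in $E_j\cup E_{j+1}$, and has integrals $1$ and $-1$
over these ellipses. Bogovskii's theorem corrects the divergence to $\dv\phi_j$ by means of a
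field independent of $\delta$. Hence
$\limsup\delta^2\|\nabla\phi_\alpha\|^2\le r|\alpha|^2$.

Conversely, the flux of $\phi_\alpha$ through the $j$-th slit is $\alpha_j$. If
$\alpha_j\neq0$, every weak limit in $H^1_{loc}$ of $\delta\phi_\alpha(a_j+\delta\,\cdot)$ lies
in $\alpha_j\mathcal K$. Hence $\liminf\delta^2\|\nabla\phi_\alpha\|^2\ge r|\alpha|^2$, and the
first claim follows by polarization. The second follows from \eqref{E2}, since
$\|\nabla\pi_j\|_{-1}\le C/\delta$ and
\[
[\pi_j]_{E_i}-[\pi_j]_{E_{i+1}}=\int\pi_j\dv\phi_i=\int\nabla\phi_j:\nabla\phi_i .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
Consider a sequence $\delta\to0$ and a convergent sequence of points $(\lambda,\rho)\in K$. Put
$\kappa^2=\rho\delta^2/r$, and let $(v,w,q)$ solve \eqref{S} in $D_\delta$, with
\begin{equation}\label{norm}
\|v\|_{L^4}+\|w\|_{L^4}+\sum_j|[q]_{E_j}|=1 .
\end{equation}
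We pass to subsequences without further mention.

\medskip
\textbf{First step: compactness.}
The force $f=\kappa^2v+\lambda U_\delta v+\lambda w\nabla U_\delta$ is bounded in $H^{-1}$, so
\eqref{E2} gives $\|q\|\le C(1+\|\nabla v\|)$. Testing the first equation with $\bar v$ gives
$\|\nabla v\|^2\le C\|\nabla v\|+C\delta^2\|q\|$. Thus $v$ is bounded in $H^1$ and $q$ in
$L^2$. By the second equation $w$ is bounded in $H^1$. So $(v,w,q)$ converges weakly, and $v,w$
converge strongly in $L^4$. In each $E_j$ the limit solves \eqref{C}, so it is $c_j$ times the
solution with $q(a_{j-1})=1$. By \eqref{norm}, the $c_j$ are not all zero. Put
$M_j=\sum_{i\le j}m_ic_i$.

\medskip
\textbf{Second step: the $c_j$ satisfy \eqref{rec}.}
Let $f'=\lambda U_0v+\lambda w\nabla U_0$, which is bounded in $L^4$ and vanishes outside $E$.
We have
\[
f-f'=\kappa^2v+\lambda\delta\,(Y_\delta v+w\nabla Y_\delta).
\]
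The expression in parentheses tends weakly to $0$ in $L^{4/3}$ by Lemma \ref{est}. On a fixed
disc containing all the $D_\delta$, this space embeds compactly in $H^{-1}$. Hence
$\|f-f'\|_{-1}=o(\delta)$.

In each $E_j$ solve
\[
-\Delta v'+\nabla q'=-f',\qquad\dv v'=0,\qquad v'|_{\partial E_j}=0,\qquad
[q']_{E_j}=[q]_{E_j}.
\]
By Cattabriga's estimate, $(v',q')$ converges in $C^1(\overline E_j)\times C^0(\overline E_j)$
to the limit of $(v,q)$. In particular $\nabla v'=o(1)$ within distance $4\delta$ of the contact
points, by Lemma \ref{chamber}, and
\[
d_j:=q'|_{E_j}(a_j)-q'|_{E_{j+1}}(a_j)\longrightarrow\mu_jc_j-c_{j+1}.
\]
Put $q''=q'+\sum_{i<j}d_i$ on $E_j$. Then $q''$ has the same value $q''(a_j)$ on both sides of
$a_j$, and we extend it by this constant to the part of $D_\delta\setminus E$ near $a_j$. For
$\psi\in H^1_0(D_\delta)^2$, integration by parts gives
\[
\int_{D_\delta}\big(\nabla v':\nabla\psi-q''\dv\psi+f'\cdot\psi\big)
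=\sum_j\int_{\partial E\cap B(a_j,4\delta)}
\big(\partial_nv'-(q''-q''(a_j))\,n\big)\cdot\psi .
\]
By \eqref{E1} the right-hand side is $o(\delta)\|\nabla\psi\|$. Subtracting from the first
equation of \eqref{S}, we get
\[
\int_{D_\delta}\big(\nabla(v-v'):\nabla\psi-(q-q'')\dv\psi\big)=o(\delta)\,\|\nabla\psi\| .
\]
Take $\psi=\phi_j$, for which $\|\nabla\phi_j\|\le C/\delta$ and
$\int(q-q'')\dv\phi_j=d_j$. We use in turn the equation of $\phi_j$, the third equation of
\eqref{S} with $[\pi_j]_{E_J}=0$, and Lemma \ref{slit}:
\[
d_j=\int\pi_j\dv v+o(1)=-\kappa^2\int\pi_jw+o(1)\longrightarrow-\rho M_j .
\]
This is \eqref{rec}.

\medskip
\textbf{Third step: conclusion.}
By \eqref{rec}, $c_1=0$ would force all the $c_j$ to vanish. So $c_1\ne0$, and
$[q]_{E_1}\to c_1/\nu\ne0$. Since the sequences were arbitrary, for small $\delta$ no nonzero
solution of \eqref{S} has $[q]_{E_1}=0$. This is admissibility. Finally,
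$\chi_\delta=\int w\big/[q]_{E_1}\to\nu M_J/c_1=\nu\chi_0$.
\end{proof}

\section{Study of the zeros of $\chi_0$}

\begin{proposition}\label{design}
There exist a chain and numbers $k,\rho>0$ such that:
\begin{enumerate}
\item $\chi_0(ik,\rho)=0$, and $(k,\rho)\mapsto\chi_0(ik,\rho)$ has nonzero Jacobian at this
point;
\item $ink$ is regular for the chain for every integer $n\ge1$;
\item $\chi_0(ink,n^2\rho)\ne0$ for every integer $n\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{First step: the chain.}
Fix $\ell\geq2$ as in Proposition \ref{thin}, and let $s$ be close to $2^{-1/2}$. A \emph{cell}
contains three elongated ellipses. The first is a copy of $E_\ell$, entered on the major axis and
left on the minor axis. The other two are copies of $s^{1/4}E_\ell$, entered on the minor axis
and left on the major axis. Each of the three is followed by a straight row of unit discs. The
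chain consists of a straight row of three small discs, of radii $t_1^{1/4}$, $t_2^{1/4}$,
$t_3^{1/4}$, followed by $N$ cells.

Each elongated ellipse turns the chain by a right angle, and we turn alternately left and right.
If the rows of unit discs are long enough, the resulting staircase has no overlaps, for any $N$.
We fix their length.

Let $y(t,\lambda)=t\,m(t\lambda)$, where $m$ is the function of the unit disc, and let
$\Gamma(\lambda,s)=\gamma(\lambda)-2\gamma(s\lambda)$. For $\rho=0$ each cell multiplies $c_j$
by $e^\Gamma$, so
\begin{equation}\label{chi0}
\chi_0(\lambda,0)=\sum_{l=1}^3y(t_l,\lambda)+\hat m(\lambda,s)\,
\frac{e^{N\Gamma}-1}{e^\Gamma-1}.
\end{equation}
The last term is meromorphic in $\lambda$ and independent of $t=(t_1,t_2,t_3)$. The function
$\hat m$ does not depend on $N$, and $\hat m(0,s)>0$. Through \eqref{rec}, $\chi_0$ is defined
and analytic also for small $t_l\le0$.

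\medskip
\textbf{Second step: a family of zeros.}
For small $k>0$,
\begin{align*}
k^{-2}\re\Gamma(ik,s)&=-\gamma_2(1-2s^2)+O(k^2),\\
k^{-3}\im\Gamma(ik,s)&=-\gamma_3(1-2s^3)+O(k^2),
\end{align*}
and both sides are analytic in $(k,s)$. So $\re\Gamma$ vanishes on a curve
$s=2^{-1/2}+O(k^2)$, on which $\partial_s\re\Gamma\ne0$. Along this curve
\[
\im\Gamma=-\gamma_3(1-2^{-1/2})k^3+O(k^5)
\]
has nonzero derivative. For a large $N$, which we now fix, we obtain a point $(k_0,s_0)$ where
$\Gamma=-2\pi i/N$, the Jacobian of $(k,s)\mapsto\Gamma(ik,s)$ is nonzero, and $\hat m\neq0$.

By \eqref{chi0}, for $\rho=0$ and $t=0$ the map $(k,s)\mapsto\chi_0(ik,0)$ has a zero with
nonzero Jacobian at $(k_0,s_0)$. The implicit function theorem gives analytic functions
$k(\rho,t)$ and $s(\rho,t)$, on a small cube $\mathcal Q\subset\R^4$ centred at $0$, for which
$\chi_0(ik,\rho)=0$ and $\partial_k\chi_0\ne0$. For $\rho=0$ they are symmetric in
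$t_1,t_2,t_3$.

We shall show that (1), (2) and (3) hold at almost every point of $\mathcal Q$. It then suffices
to choose such a point with positive coordinates. We use repeatedly that the zero set of a
nontrivial analytic function has measure zero.

\medskip
\textbf{Third step: property (1).}
Let $\rho=0$ and $y_l=y(t_l,ik)$. Differentiating \eqref{rec} and using $M_J=0$, we get
\[
\partial_\rho\chi_0=\sum_{j<J}\frac{M_j(M_J-M_j)}{c_{j+1}}=-\sum_{j<J}\frac{M_j^2}{c_{j+1}} .
\]
Exchanging $t_1$ and $t_2$ leaves $k$, $s$ and $\partial_k\chi_0$ unchanged. It changes only the
first term of the last sum, from $y_1^2$ to $y_2^2$.

Suppose that the Jacobian in (1) vanished identically, that is,
$\partial_\rho\chi_0\in\R\,\partial_k\chi_0$ on $\mathcal Q$. Applying this to all permutations
of $t$, we see that $y_1^2,y_2^2,y_3^2$ lie on a real line in $\C$. But
\[
y_l^2=b_0^2t_l^2+2ib_0b_1k\,t_l^3+O(t_l^4),
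\]
and $b_0b_1\neq0$ by Lemma \ref{disc}. For $t=\epsilon(1,2,3)$ the triangle with these three
vertices has area $c\,\epsilon^5+O(\epsilon^6)$ with $c\ne0$. This is a contradiction.

\medskip
\textbf{Fourth step: properties (2) and (3).}
Fix $n\ge2$ and let $\rho=0$. Consider the real $3\times3$ matrix whose $l$-th column is
\[
\big(\re\partial_ty(t_l,ik),\ \ \im\partial_ty(t_l,ik),\ \ \re\partial_ty(t_l,ink)\big).
\]
We have $\partial_ty(t,ik)=b_0+2ib_1kt-3b_2k^2t^2+O(t^3)$. So the determinant at
$t=\epsilon(1,2,3)$ is
\[
-12\,b_0b_1b_2\,k_0^3(n^2-1)\,\epsilon^3+O(\epsilon^4),
\]
and the matrix is invertible on a nonempty open set $\mathcal O$ of values of $t$.

On $\mathcal O$ the first two rows are independent, so $t\mapsto(k,s)$ is a submersion. Hence
none of the functions $k$, $sk$, $t_lk$ is constant. Property (2) fails only where one of them
takes its value in a certain countable set, by Lemma \ref{chamber}. So (2) holds almost
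everywhere in $\mathcal Q$, and also almost everywhere in $\mathcal O$.

At a point of $\mathcal O$ where (2) holds, choose a direction $\dot t\in\R^3$ which is
annihilated by the first two rows and not by the third. In this direction $\dot k=\dot s=0$, so
by \eqref{chi0} the derivative of $\re\chi_0(ink,0)$ is not zero. Therefore
$\chi_0(ink,n^2\rho)$, which is a quotient of analytic functions on $\mathcal Q$, does not vanish
identically. This proves (3) almost everywhere.
\end{proof}

\section{Removal of resonances and Lyapunov--Schmidt reduction}

Proposition \ref{limit} controls only finitely many harmonics for a given $\delta$. We deal with
the others by analytic continuation with respect to the domain.

\begin{proposition}\label{nonres}
There exist a smooth, bounded, simply connected domain $D_*$ and $\varepsilon>0$ such that
$D_*^\theta$ has a simple nonresonant neutral point whenever $\|\theta\|_{C^1}<\varepsilon$.
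\end{proposition}

\begin{proof}
Take the chain and the point $(k_*,\rho_*)$ given by Proposition \ref{design}. The functions in
Proposition \ref{limit} are holomorphic, so their derivatives converge as well. Hence there are
a neighbourhood $\mathcal V\subset(0,\infty)^2$ of $(k_*,\rho_*)$ and $\delta_0>0$ with the
following property. For $\delta<\delta_0$ the function
$(k,\rho)\mapsto\chi_\delta(ik,\rho\delta^2/r)$ has exactly one zero $(k_\delta,\rho_\delta)$
in $\mathcal V$, its Jacobian there is nonzero, and $(k_\delta,\rho_\delta)\to(k_*,\rho_*)$ as
$\delta\to0$. By Proposition \ref{char},
\[
\kappa_\delta=\delta\sqrt{\rho_\delta/r},\qquad R_\delta=k_\delta/\kappa_\delta
\]
is a simple neutral point of $D_\delta$. It is the only neutral point with
$(\kappa R,r\kappa^2/\delta^2)\in\mathcal V$. Let $\mathcal B_\delta$ and $Z_{n,\delta}$ be the
ball and the sets attached to it by Lemma \ref{basic}.

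Fix $n\ge2$, and call $\delta$ \emph{bad} if $Z_{n,\delta}=\mathcal B_\delta$. If $\delta'$ is
close to $\delta$, then $D_{\delta'}=D_\delta^{\theta'}$ for a small smooth
$\theta'\in\mathcal B_\delta$. By uniqueness in $\mathcal V$, the neutral point continued from
$D_\delta$ to $D_{\delta'}$ is $(\kappa_{\delta'},R_{\delta'})$. The map
$\theta\mapsto\theta'+\theta\circ(\mathrm{id}+\theta')$ is an affine homeomorphism of
$\mathcal C$, which identifies the deformations of $D_{\delta'}$ with deformations of
$D_\delta$. Hence $\delta'$ is bad if and only if $Z_{n,\delta}$ contains a neighbourhood of
$\theta'$. By Lemma \ref{basic} this holds if and only if $\delta$ is bad. So either every
$\delta\in(0,\delta_0)$ is bad, or none is.

On the other hand, by Propositions \ref{limit} and \ref{design},
\[
\chi_\delta(ink_\delta,n^2\kappa_\delta^2)\longrightarrow
\nu(ink_*)\,\chi_0(ink_*,n^2\rho_*)\ne0 .
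\]
Thus $0\notin Z_{n,\delta}$ for small $\delta$, and no $\delta$ is bad.

Now fix any $\delta<\delta_0$. All the sets $Z_{n,\delta}$ are closed and nowhere dense. After
shrinking $\mathcal B_\delta$, only finitely many of them are nonempty, by Lemma \ref{basic}(1).
The complement of their union is therefore open and nonempty. We take a smooth $\theta$ in it and
put $D_*=D_\delta^\theta$.
\end{proof}

It remains to pass from the linear mode to solutions of $F=0$. The argument is that of the Hopf
bifurcation theorem \cite{CR}, with the axial variable in the role of time as in \cite{Ki}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $D$ be smooth, and let $(\kappa_0,R_0)$ be a simple nonresonant neutral point, with null
vectors $\varphi$ and $\varphi^*$. The linearization $\mathcal L$ of $F(\cdot\,;\kappa_0,R_0)$
at $0$ is a compact perturbation of the Stokes operator of the periodic pipe, so it is Fredholm
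of index zero.

We determine its kernel by Fourier series. On the mode $n=0$, the pair $(v,p)$ solves the
homogeneous Stokes system in $D$, so it vanishes, and then $\Delta w=0$ gives $w=0$. The modes
$|n|\ge2$ contribute nothing, by nonresonance and complex conjugation. Thus
\[
\ker\mathcal L=\{\re(A\varphi e^{iz}):A\in\C\}.
\]
The range of $\mathcal L$ has real codimension two, so it is the kernel of the complex valued
functional $\Pi(G)=\langle G,\varphi^*e^{-iz}\rangle$.

Put $\varphi_0=\re(\varphi e^{iz})$. Fix a closed complement of $\ker\mathcal L$ and a projection
onto the range of $\mathcal L$. For real $(a,\kappa,R)$ near $(0,\kappa_0,R_0)$, the analytic
implicit function theorem gives a unique small $\Psi(a,\kappa,R)$ in the complement for which
the projection of $F(a\varphi_0+\Psi;\kappa,R)$ vanishes. It satisfies $\Psi(0,\kappa,R)=0$ and
$\partial_a\Psi(0,\kappa_0,R_0)=0$. For $a\neq0$ the remaining equation is
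\[
H(a,\kappa,R):=a^{-1}\,\Pi\big(F(a\varphi_0+\Psi;\kappa,R)\big)=0 .
\]
The function $H$ extends analytically to $a=0$ and vanishes at $(0,\kappa_0,R_0)$. Since
$\Pi\circ\mathcal L=0$, at this point
\[
\partial_\kappa H=\pi\,\langle\partial_\kappa L\,\varphi,\varphi^*\rangle,\qquad
\partial_RH=\pi\,\langle\partial_RL\,\varphi,\varphi^*\rangle .
\]
These numbers are independent over $\R$. So $H=0$ is solved by analytic functions $\kappa_a$ and
$R_a$, and we obtain zeros $a\varphi_0+O(a^2)$ of $F(\cdot\,;\kappa_a,R_a)$.

The corresponding weak solutions of \eqref{NS} are smooth up to the boundary, by the regularity
theory of the stationary Navier--Stokes system \cite[Chapter IX]{Ga}. The velocity of $\varphi$
is not zero. Hence for small $a\ne0$ the first Fourier coefficient of $u_a$ does not vanish, and
the least period of $u_a$ is $T_a=2\pi/\kappa_a$. Together with Proposition \ref{nonres}, this
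proves the theorem.
\end{proof}

\end{document}
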